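\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1.1in]{geometry}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\C{{\mathbb C}}
\def\F{{\mathbb F}}\def\A{{\mathbb A}}
\def\O{{\mathcal O}}\def\I{{\mathcal I}}\def\cP{{\mathcal P}}\def\cA{{\mathcal A}}
\def\cR{{\mathcal R}}\def\cX{{\mathcal X}}\def\cY{{\mathcal Y}}\def\cM{{\mathcal M}}
\def\h{{\mathfrak h}}\def\a{{\mathfrak a}}\def\fo{{\mathfrak o}}
\def\x{{\bf x}}\def\y{{\bf y}}\def\e{\epsilon}
\def\GL{{\rm GL}}\def\SL{{\rm SL}}\def\Cl{{\rm Cl}}
\def\Disc{{\rm Disc}}\def\disc{{\rm disc}}\def\tr{{\rm tr}}\def\fin{{\rm fin}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

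\begin{document}

\title{The mean number of $3$-torsion elements in the class groups of quadratic orders in thin families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bhargava and Varma found the mean number of 3-torsion elements in the class groups of quadratic orders, for families defined by local conditions that admit every maximal order at every large prime. Such families have positive density. We extend their theorem to families of density zero, in which ramification is forbidden outside an arbitrary set of primes of positive lower density. For instance, the mean is $4/3$ over the real quadratic fields whose discriminants are sums of two squares.

We also treat the discriminants up to $X$ with no prime factor above $(\log X)^A$, for a large constant $A$. This family is sparse by a power of $X$. The proofs rest on a parametrization of pairs of binary cubic forms by isotropic planes in lattices of rank~8.
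\end{abstract}

\section{Introduction}

Davenport and Heilbronn~\cite{DH} showed that the class group of a quadratic field has, on average, $2$ elements of order dividing 3 in the imaginary case and $4/3$ in the real case. Bhargava and Varma~\cite{BV} extended this to families of quadratic orders, as follows.

For a quadratic order $\O$, write $\Cl_3(\O)$ and $\I_3(\O)$ for the 3-torsion subgroups of its class group and of its group of invertible fractional ideals. For each prime $p$, let $\Sigma_p$ be a nonempty set of isomorphism classes of orders in \'etale quadratic $\Q_p$-algebras. Let $\Sigma$ be the family of orders $\O$ in quadratic fields with $\O\otimes\Z_p\in\Sigma_p$ for all $p$, and set
\[
M_\Sigma:=\prod_p\frac{\sum_{\fo\in\Sigma_p}|\I_3(\fo)|/\Disc_p(\fo)}{\sum_{\fo\in\Sigma_p}1/\Disc_p(\fo)},
\]
where $\Disc_p$ is the discriminant as a power of $p$. By \cite[Thm.~7]{BV}, this is the cubic mass of \cite{BV}. The family is {\it acceptable} if $\Sigma_p$ contains all maximal orders for all large $p$. Averages are always taken by absolute discriminant.

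\begin{theorem}[{\cite[Thms.~3 and 8]{BV}}]\label{bv}
Let $\Sigma$ be acceptable.
\begin{itemize}
\item[{\rm (a)}] Over the imaginary orders in $\Sigma$, the mean of $|\Cl_3(\O)|$ is $1+M_\Sigma$, and that of $|\Cl_3(\O)|-|\I_3(\O)|$ is $1$.
\item[{\rm (b)}] Over the real orders in $\Sigma$, the mean of $|\Cl_3(\O)|$ is $1+\frac13M_\Sigma$, and that of $|\Cl_3(\O)|-\frac13|\I_3(\O)|$ is $1$.
\end{itemize}
\end{theorem}

Acceptability forces $\Sigma$ to have positive density, so that it can be approximated by finitely many congruence conditions. It excludes, for example, the discriminants that are sums of two squares. Strong error terms are now known in the Davenport--Heilbronn theorems, by work of Bhargava, Taniguchi and Thorne~\cite{BTT} and, for the count of cubic fields, of Ahlquist~\cite{Ah}. But once a positive proportion of the primes must be sifted from the discriminant, such estimates give bounds and not asymptotics. Bounds of this kind, for sums of $|\Cl_3|$ with multiplicative weights, are due to Chan, Koymans, Pagano and Sofos~\cite{CKPS}. The closest asymptotic result in the literature is that of Koymans, Lemke Oliver, Sofos and Thorne~\cite{KLST} on 6-torsion, where the weight is essentially the divisor function.

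In this article we extend Theorem~\ref{bv} to families of density zero. Let $\cP$ be a set of primes. We call $\Sigma$ {\it $\cP$-acceptable} if, for all large $p$, the set $\Sigma_p$ contains both unramified maximal orders, and contains both ramified maximal orders if $p\in\cP$ and neither if $p\notin\cP$. Nothing is assumed about nonmaximal orders. Acceptability is the case in which $\cP$ consists of all primes.

\begin{theorem}\label{main}
Let $\cP$ be any set of positive lower density in the primes, and let $\Sigma$ be $\cP$-acceptable.
\begin{itemize}
\item[{\rm (a)}] If $\Sigma$ contains an imaginary order, then the mean of $|\Cl_3(\O)|-|\I_3(\O)|$ over the imaginary orders in $\Sigma$ is $1$.
\item[{\rm (b)}] If $\Sigma$ contains a real order, then the mean of $|\Cl_3(\O)|-\frac13|\I_3(\O)|$ over the real orders in $\Sigma$ is $1$.
\end{itemize}
\end{theorem}

No regularity of $\cP$ is needed here. Under a mild regularity condition, the mass formula also survives.

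\begin{theorem}\label{mass}
Suppose that $\cP$ has a positive natural density, and that $\sum_{p\in\cP,\,\chi(p)=-1}1/p$ diverges for every nontrivial quadratic character $\chi$. Let $\Sigma$ be $\cP$-acceptable.
\begin{itemize}
\item[{\rm (a)}] The mean of $|\Cl_3(\O)|$ over the imaginary orders in $\Sigma$ is $1+M_\Sigma$.
\item[{\rm (b)}] The mean of $|\Cl_3(\O)|$ over the real orders in $\Sigma$ is $1+\frac13M_\Sigma$.
\end{itemize}
\end{theorem}

Since $\I_3(\O)$ is trivial when $\O$ is maximal, Theorem~\ref{main} gives:

\begin{corollary}\label{fields}
Let $\cP$ have positive lower density, and consider the quadratic fields all of whose ramified primes lie in $\cP$. The mean number of $3$-torsion elements in their class groups is $2$ for the imaginary fields, if there are any, and $4/3$ for the real fields. In particular, it is $4/3$ for the real quadratic fields whose discriminants are sums of two squares.
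\end{corollary}

Some hypothesis on $\cP$ is necessary.

\begin{example}{\em
Let $\Sigma_2$ consist of the orders in $\Q_2(i)$, and for odd $p$ let $\Sigma_p$ consist of the orders in unramified algebras. This family is $\emptyset$-acceptable. Its imaginary members are the orders in $\Q(i)$, and $|\Cl_3(\O)|-|\I_3(\O)|=0$ for every one of them.}
\end{example}

If the local conditions may vary with $X$, we can reach much sparser families.

\begin{theorem}\label{smooth}
There is an absolute constant $A$ with the following property. Consider all quadratic orders, or all maximal ones, whose discriminants $D$ have a given sign, satisfy $|D|\le X$, and have no prime factor greater than $y$. As $X\to\infty$, the means in Theorem~$\ref{main}$ tend to $1$, uniformly for $y\ge(\log X)^A$.
\end{theorem}

When $y=(\log X)^A$, there are only $X^{1-1/A+o(1)}$ such orders.

These results all follow from a single estimate. Put $u=1$ for negative and $u=\frac13$ for positive discriminants. If $D$ is the discriminant of an order $\O$ in a quadratic field, let
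\[
\Delta(D):=|\Cl_3(\O)|-u\,|\I_3(\O)|-1,
\]
and let $\Delta(D):=0$ for all other integers $D$.

\begin{theorem}\label{bilinear}
There is an absolute constant $\delta>0$ such that, for $1\le N\le X^\delta$ and any complex numbers $\beta_n$ with $|\beta_n|\le1$,
\[
\sum_{m\in\Z}\ \Bigl|\sum_{\substack{N<n\le2N\\ |mn|\le X}}\beta_n\,\Delta(mn)\Bigr|\ll_\e X^{1+\e}N^{-1/4}.
\]
\end{theorem}

We have not computed $\delta$, and it is far too small to handle prime discriminants. We also cannot treat conditions that distinguish the two ramified maximal orders at a positive proportion of primes, because these are not multiplicative in $D$.

We close the introduction with an outline of the method. By Cauchy--Schwarz, Theorem~\ref{bilinear} reduces to counting pairs of binary cubic forms $f,g$ whose discriminants have a given nonsquare ratio. In Section~2 we fix the leading coefficient of $g$ and attach to such a pair an isotropic plane in a quadratic lattice of rank~8. The underlying algebra is a unitary form of Haile's description~\cite{Ha} of the Clifford algebra of a binary cubic form. Section~3 gives an elementary bound for the mean square of $|\Cl_3|$, which is needed to control the cusp.

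In Section~4 we count the pairs. The lattices fill out closed orbits of ${\rm PU}(2,1)$ inside closed orbits of ${\rm SO}(4,4)$, and these equidistribute by the theorem of Einsiedler, Margulis and Venkatesh~\cite{EMV}. This use of equidistribution is in the spirit of Ellenberg and Venkatesh~\cite{EV}. Section~5 proves Theorem~\ref{bilinear} by Linnik's dispersion method. Section~6 deduces the other theorems by extracting a small factor from the discriminant, as in the method of Daboussi and K\'atai~\cite{Ka}.

\section{Parametrization of pairs of binary cubic forms}

\subsection{Binary cubic forms and 3-torsion}\label{recall}

Let $V_\Z$ be the lattice of forms $f=ax^3+3bx^2y+3cxy^2+dy^3$ with $a,b,c,d\in\Z$. The Hessian of $f$ has coefficients $b^2-ac$, $ad-bc$, $c^2-bd$, and we write $\disc(f)$ for its discriminant. The form $f$ is {\it projective} if these coefficients generate the unit ideal. The quantities $a$, $P_f=b^2-ac$ and $U_f=a^2d-3abc+2b^3$ are unchanged by the {\it shifts} $x\mapsto x+jy$, and
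\begin{equation}\label{syz}
U_f^2-4P_f^3=a^2\,\disc(f).
\end{equation}
If $a\neq0$, then $f$ is determined up to shifts by $(a,P_f,U_f)$ and $b\bmod a$.

Suppose that $p$ is odd, $p^2\nmid a$ and $a^2\mid U^2-4P^3$. Then, up to shifts, at most one form over $\Z_p$ has invariants $(a,P,U)$, and there is one unless $p\mid a$, $p\mid P$ and $p^2\nmid U$. Indeed, one takes $b=U/2P$ if $p\mid a$ and $p\nmid P$, and $b=0$ otherwise.

Let $h^*(D)$ be the number of $\SL_2(\Z)$-classes in $V_\Z$ of discriminant $D\neq 0$, and $h(D)$ the number that are irreducible and projective. We use two facts from \cite{BV}. First, by \cite[\S\S2.2--2.4]{BV},
\begin{equation}\label{hdelta}
\Delta(D)=u\,h(D)-1\qquad\mbox{for nonsquare discriminants }D\neq-3.
\end{equation}
Second, by the local computations in \cite[\S2.3 and \S6]{BV}, the map $\disc$ carries Haar measure on the projective forms in $V_{\Z_p}$ to $\bar h_p(D)\,dD$. Here $\bar h_p=1-p^{-2}$ on $\Z_p$ for odd $p$, while $\bar h_2=2(1-2^{-2})$ on $D\equiv0,1\pmod 4$. These functions vanish elsewhere.

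Write $\Cl_3(D)$ for the group attached to the order of discriminant $D$. If $d$ is fundamental, the conductor exact sequence and (\ref{hdelta}) give
\begin{equation}\label{cond}
|\Delta(dk^2)|+|\I_3(dk^2)|\ll|\Cl_3(dk^2)|\ll3^{\omega(k)}|\Cl_3(d)|.
\end{equation}
By class field theory (see \cite[\S5.1]{BV}), the right side also bounds the number of \'etale cubic algebras of discriminant $dj^2$ with $j\mid k$. This remains true for $d=1$ if we read $|\Cl_3(1)|=1$. An \'etale cubic algebra $L$ has $O(j^{1/3+\e})$ orders of index $j$, since their generating series is $\zeta_L(s)\zeta(2s)\zeta(3s-1)/\zeta_L(2s)$ by \cite{DW}. The Delone--Faddeev correspondence therefore gives
\begin{equation}\label{hstar}
h^*(D)\ll k^{1/3+\e}|\Cl_3(d)|\qquad\mbox{when }-27D=dk^2.
\end{equation}

\subsection{Pairs of forms and isotropic planes}

Fix positive integers $n,n',t$ such that $\kappa=n/n'$ is not a square. Let $\cX$ be the hypersurface of triples $\x=(f,P,U)$ with
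\begin{equation}\label{X}
t^2\,\disc(f)=\kappa\,(U^2-4P^3).
\end{equation}
By (\ref{syz}), a pair of forms with $\disc(f)=\kappa\,\disc(g)$ and $g(1,0)=t$ gives the point $(f,P_g,U_g)$ of $\cX$. Let $\cX'$ be the open set on which the Hessian of $f$ is nonzero. It is smooth and its complement has codimension 2, so $\cX$ is normal.

Put $\vartheta=\sqrt{-3\kappa}$ and $K=\Q(\vartheta)$. Let $E$ be a field in which $6nn't\neq0$. Let $\cA$ be an Azumaya algebra of degree 3 over $E[\vartheta]$, with an involution $\sigma$ of the second kind. The elements of trace 0 fixed by $\sigma$ form an 8-dimensional $E$-space $\h$, with bilinear form $\tr(AB)$. An {\it isotropic pair} is a basis $(A,B)$ of a totally isotropic plane in $\h$. With $J=AB-BA$ and $F=\det(xA+yB)$, we define its {\it invariants} $(f,P,U)$ by
\begin{equation}\label{inv}
F=\frac{f}{\kappa t},\qquad \tr J^2=-\frac{18P}{\kappa t^2},\qquad \det J=\frac{3\vartheta U}{\kappa^2t^3}.
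\end{equation}

\begin{lemma}\label{param}
The invariants of an isotropic pair with $f\ne0$ satisfy $(\ref{X})$. Conversely, let $\x\in\cX(E)$ have $f\neq0$, and suppose that $\x\in\cX'$ or $(P,U)\neq(0,0)$. Then $\x$ comes from a quadruple $(\cA,\sigma,A,B)$, which is unique up to a unique $E[\vartheta]$-isomorphism. The words of length at most $8$ in $A$ and $B$ span $\cA$.
\end{lemma}

\begin{proof}
By Galois descent we may assume that $E$ is separably closed, so that $\h=\mathfrak{sl}_3$. After a change of basis of the plane, $\det A=\alpha^3\neq0$ and $F$ has no $x^2y$ term. Then $A^3=\alpha^3$ and $\tr B=\tr AB=\tr A^2B=0$. With $\omega$ a primitive cube root of unity, we may therefore take
\begin{equation}\label{normal}
A=\alpha\begin{pmatrix}1&&\\&\omega&\\&&\omega^2\end{pmatrix},\qquad
B=\begin{pmatrix}0&b_1&b_3'\\ b_1'&0&b_2\\ b_3&b_2'&0\end{pmatrix}.
\end{equation}
Put $\xi_i=b_ib_i'$, so that isotropy means $\xi_1+\xi_2+\xi_3=0$. Also put
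\[
s=b_1b_2b_3,\quad s'=b_1'b_2'b_3',\quad r=\omega^2\xi_1+\xi_2+\omega\xi_3,\quad r'=\omega\xi_1+\xi_2+\omega^2\xi_3.
\]
Direct computation gives
\[
F=\alpha^3x^3-\alpha r\,xy^2+(s+s')y^3,\qquad \tr J^2=6\alpha^2r',\qquad \det J=\sqrt{-27}\,\alpha^3(s-s').
\]
So giving the invariants is the same as giving $\xi_1,\xi_2,\xi_3,s,s'$. Since $r^3+r'^3=27\xi_1\xi_2\xi_3$, equation (\ref{X}) is equivalent to $ss'=\xi_1\xi_2\xi_3$.

The hypothesis on $\x$ says that these five numbers are not all zero. Hence $s$, $s'$ or some $\xi_i\xi_j$ with $i\neq j$ is nonzero. By symmetry, assume that $s\ne0$ or $\xi_1\xi_2\neq0$. Conjugating by a diagonal matrix makes $b_1=b_2=1$. Then $b_3=s$, $b_1'=\xi_1$, $b_2'=\xi_2$, and $b_3'$ equals $\xi_3/s$ or $s'/\xi_1\xi_2$. This gives existence and uniqueness up to conjugacy.

The diagonal idempotents $e_i$ are quadratic polynomials in $A$. Every other matrix unit is a multiple of some $e_iBe_j$ or $e_iBe_jBe_k$. Thus the words span, and the pair has no nontrivial automorphism.
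\end{proof}

\begin{remark}\label{bounded}{\em
The proof is quantitative. Suppose that $\bar E$ has an absolute value and that $M\geq1$ bounds the coefficients of $F$, $\tr J^2$ and $\det J$. Suppose that $M$ also bounds the reciprocals of $6$, of $\det A$, and of the largest coefficient of the Hessian of $F$. Choose the normal form belonging to the largest of $|s|,|s'|,|\xi_i\xi_j|$. Then the entries of $A$ and $B$ are $O(M^{O(1)})$, and so are the coefficients expressing the matrix units in terms of words. In the nonarchimedean case the implied multiplicative constant is 1.}
\end{remark}

Let $H$ be the group of $E[\vartheta]$-automorphisms of $(\cA,\sigma)$, a form of ${\rm PGL}_3$. Let $\cY$ be the 13-dimensional variety of isotropic pairs, and $\pi$ the map to invariants. The normal forms show that $\pi^{-1}(\cX')\to\cX'$ is an $H$-torsor.

In particular, in characteristic 0 the trace of a word in $A,B$ is a regular function on $\cX'$, and hence on $\cX$. It is therefore a universal polynomial over $\Q$ in $F$, $\tr J^2$ and $\det J$, homogeneous for the weights $3,4,6$. We fix a sufficiently divisible constant $c_0$, which is a multiple of 6 and of the denominators of these polynomials for words of length at most~9.

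\subsection{The lattice attached to a pair}

Let $\x\in\cX(\Z_p)$ with $f$ projective, and let $(\cA,\sigma,A,B)$ be its quadruple over $\Q_p$. Call $p$ {\it bad} if $p\mid c_0nn'$, if $p^2\mid t$, or if $p\mid(t,P)$. Call $p$ {\it special} if it divides $t$ and is not bad, and {\it ordinary} in the remaining case.

If $p$ is ordinary or bad, let $\Lambda_p$ be the intersection of $\h$ with the $(\O_K\otimes\Z_p)$-span of the words of length at most 8. If $p$ is special, use instead the span of
\begin{equation}\label{basis}
A,\ B;\qquad tA^2,\ tAB,\ tBA,\ tB^2;\qquad t^2[J,A],\ t^2[J,B].
\end{equation}
In each case $\Lambda_p$ contains $\Z_pA+\Z_pB$ and depends only on this module. For an integral point $\x$, the $\Lambda_p$ are the completions of a lattice $\Lambda\subset\h$.

\begin{lemma}\label{lattice}
\begin{itemize}
\item[{\rm (a)}] For a fixed power $\rho$ of $c_0nn't$, there is a matrix model of $\cA$ over $\bar\Q_p$ in which $\rho\,\mathfrak{sl}_3(\bar\Z_p)\subset\Lambda_p\otimes\bar\Z_p\subset\rho^{-1}\mathfrak{sl}_3(\bar\Z_p)$. If $p$ is bad, then changing $A,B$ by elements of $\rho\Lambda_p$ does not change $\Lambda_p$.
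\item[{\rm (b)}] Suppose that $p$ is not bad. Then $\Lambda_p$ is self-dual. If an isotropic pair in $\Lambda_p$ has invariants $(f',P',U')$ with $f'\neq0$, then $f'\in V_{\Z_p}$, and $(t,P',U')$ comes from a form in $V_{\Z_p}$. If $f'$ is projective and $p\nmid(t,P')$, then the lattice of this pair is again $\Lambda_p$.
\item[{\rm (c)}] Suppose that $p$ is special. Then $\Lambda_p$ determines a sublattice $\Lambda^0_p$ whose stabilizer in $H(\Q_p)$ moves $\Lambda_p$ to $\gg p$ distinct lattices.
\item[{\rm (d)}] Suppose that $p$ is not bad and divides $t\,f(1,0)$ exactly once. Then, given $A$, there are at most $6$ possibilities for $\Lambda_p$.
\end{itemize}
\end{lemma}

\begin{proof}
As $f$ is projective, it takes a value dividing 6 on $\Z_p^2$. So, if $p$ is not special, Remark~\ref{bounded} applies after a change of basis. This gives (a), the last assertion following from Nakayama's lemma. If $p$ is ordinary, the words span a maximal order. This gives (b), because a maximal order contains no other.

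Now let $p$ be special, and extend scalars to $\O'=\Z_p^{\rm ur}[\sqrt p]$. Put $\tilde A=\sqrt t\,A$ and $\tilde B=\sqrt t\,B$, and let $\tilde J$ be their commutator. The invariants of this pair are integral, its cubic form $\sqrt t\,f/\kappa$ vanishes modulo $\sqrt p$, and $\tr\tilde J^2$ is a unit. So words of length at most 9 have integral trace. The trace vanishes in lengths $1,2,5$, and vanishes modulo $\sqrt p$ in length 3.

Let $\cR$ be the $\O'$-span of
\[
1;\qquad\tilde A,\ \tilde B;\qquad \tilde A^2,\ \tilde A\tilde B,\ \tilde B\tilde A,\ \tilde B^2;\qquad[\tilde J,\tilde A],\ [\tilde J,\tilde B].
\]
Put $q=\tr\tilde A^2\tilde B^2$. The identity $\tr(x\tilde A+y\tilde B)^4=0$ shows that $\tr(\tilde A\tilde B)^2=-2q$ and $\tr\tilde J^2=-6q$, and that the four quadratic words have Gram determinant $-3q^4$. The pairing between the linear and the cubic elements has determinant $\pm(\tr\tilde J^2)^2$. Hence $\cR$ is self-dual. Products of its elements pair integrally with $\cR$, so $\cR$ is a ring, and thus a maximal order.

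The elements (\ref{basis}) are obtained from the last eight generators of $\cR$ by multiplying the linear ones by $t^{-1/2}$ and the cubic ones by $t^{1/2}$. This gives (a). The same trace computations show that $\Lambda_p$ is self-dual.

Let $(A',B')$ be another pair in $\Lambda_p$. Then $\sqrt t\,(A',B')$ lies in $\cR^2$, and is congruent modulo $\sqrt p$ to $(\tilde A,\tilde B)\gamma$ for some $2\times2$ matrix $\gamma$. So $f',P',U'$ are integral, and $tJ'\equiv(\det\gamma)\tilde J$. If $p\mid P'$, then $\det\gamma\equiv0$. In that case $p^{3/2}$ divides $\det(tJ')$, and therefore $p^2\mid U'$. By \S\ref{recall}, $(t,P',U')$ thus always comes from an integral form. If $p\nmid P'$, the congruence shows that the elements (\ref{basis}) for $(A',B')$ lie in $\Lambda_p\otimes\O'$. Both lattices are self-dual, so they coincide. This proves (b).

The order $\cR$ is generated by $\sqrt t\,\Lambda_p$. Put $\Lambda_p^0=\h\cap\cR$. For all but $O(1)$ residues $s\bmod p$, the unitary element $(1+s\tilde J)(1-s\tilde J)^{-1}$ is a unit of $\cR$, and so stabilizes $\Lambda_p^0$. These elements move the plane $\langle\tilde A,\tilde B\rangle$ modulo $\sqrt p$, which is spanned by the reduction of $\sqrt t\,\Lambda_p$, along a rational curve of bounded degree. The curve is nonconstant, since $[\tilde J,\tilde A]$ is not in the plane. This proves (c).

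For (d), note that a matrix whose cube is a uniformizer generates a discrete valuation ring, and so lies in just three maximal orders. Apply this to $A$ over $\Z_p^{\rm ur}$ if $p$ is ordinary, and to $\tilde A$ over $\O'$ if $p$ is special. In the latter case $\Lambda_p^0$ is obtained from (\ref{basis}) by multiplying $A,B$ by $p$. Its discriminant group is a nondegenerate quadratic space of dimension 4 over $\F_p$, and $\Lambda_p/\Lambda_p^0$ is one of the two isotropic planes through $A$.
\end{proof}

\section{An upper bound for the mean square of the number of 3-torsion elements}

We need the following bound. The exponent $23/18$ of Heath-Brown and Pierce~\cite{HBP} would not suffice.

\begin{proposition}\label{square}
We have $\sum_{|d|\le X}|\Cl_3(d)|^2\ll X^{1+\e}$, the sum being over fundamental discriminants. Consequently $\sum_{0<|D|\le X}h^*(D)^2\ll X^{1+\e}$.
\end{proposition}

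The second assertion follows from the first and (\ref{hstar}). By Scholz's reflection theorem, it suffices to treat the fields of discriminant $-d$ with $X<d\le2X$.

\subsection{Triples of ideal classes}

In each class $I$ of order 3, choose an integral ideal $\a$ of least norm $m\ll\sqrt X$. Write $\a^3=(\alpha)$ with $\alpha=(x+a\sqrt{-d})/2$. If two such generators have rational ratio, then the ratio is a cube, by taking norms, and the classes agree. For the same reason $\alpha$ is not rational. So we may take $a>0$, and $I\mapsto x/a$ is injective.

A {\it triple} consists of distinct classes $I_1,I_2,I_3$ of order 3 with product 1. Write $\a_1\a_2\a_3=(\alpha_0)$, where $\alpha_0=(x_0+\tau\sqrt{-d})/2$ and $\alpha_0^3=\alpha_1\alpha_2\alpha_3$. Choose complex cube roots $\beta_i$ of $\alpha_i$ with product $\alpha_0$. Put $[\xi]=(\xi-\bar\xi)/\sqrt{-d}$. For $\{i,j,k\}=\{1,2,3\}$, let
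\[
y_i=[\beta_i^2\bar\beta_j\bar\beta_k],\qquad z_i=[\beta_i\bar\beta_j^2\bar\beta_k^2].
\]
The bracketed numbers are algebraic integers, equal to $\alpha_i\bar\alpha_0/m_i$ and $\alpha_i\bar\alpha_0^2/m_i^2$. Hence $y_i,z_i\in\Z$, and
\begin{equation}\label{my}
2m_iy_i=a_ix_0-\tau x_i.
\end{equation}
In particular, at most one $y_i$ vanishes. Writing the $\beta_i$ in polar form and converting products of sines to sums, we find that
\begin{equation}\label{yz}
y_i^2=\tau^2m_i+a_iz_i,\qquad y_jy_k=a_ja_km_i+\tau z_i.
\end{equation}
Eliminating $z_i$ gives
\begin{equation}\label{key}
\tau y_i^2-a_iy_jy_k=e\,m_i,\qquad\mbox{where }e=\tau^3-a_1a_2a_3.
\end{equation}
Call the triple {\it degenerate} if $\tau e=0$.

\begin{lemma}\label{degen}
As $|\Cl_3(-d)|\to\infty$, the number of degenerate triples is $o(|\Cl_3(-d)|^2)$.
\end{lemma}

\begin{proof}
If $\tau=0$, then the images of the $\alpha_i$ in $\C^\times/\R^\times$ have trivial product. If $e=0$, then $\tau\ne0$, and (\ref{key}) shows that $y_i/a_i^{1/3}$ is independent of $i$. By (\ref{my}), the three points $(m_i/a_i^{2/3},x_i/a_i)$ on the real elliptic curve $Y^2=4T^3-d$ are then collinear, so their sum is zero.

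In both cases we have an injection $\psi$ from the classes of order 3 to an abelian group with three 3-torsion elements, such that $\sum\psi(I_i)=0$. Let $\Gamma$ be the graph of $\psi$, and suppose that there are $\gg|\Gamma|^2$ such triples. The Balog--Szemer\'edi--Gowers theorem \cite{TV} gives $\Gamma'\subset\Gamma$ with $|\Gamma'|\gg|\Gamma|$ and $|\Gamma'+\Gamma'|\ll|\Gamma|$. By Pl\"unnecke's inequality, the fourfold sumset of $\Gamma'$ has $O(|\Gamma|)$ elements. But $\gamma+3\gamma'$ takes at least $|\Gamma'|^2/3$ values for $\gamma,\gamma'\in\Gamma'$, since $3\gamma'$ has trivial first coordinate. So $|\Gamma|$ is bounded.
\end{proof}

Let $m_4$ be the least norm in the class $I_2I_3^{-1}$. Every subgroup of order 9 in $\Cl_3(-d)$ contains a triple with $m_4\ge m_1,m_2,m_3$. By Lemma~\ref{degen}, it suffices to show that there are $O(X^{1+\e})$ nondegenerate triples with this property, as $d$ varies.

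\subsection{Counting nondegenerate triples}

Restrict to dyadic ranges $m_i\asymp M_i$, and put $T=(M_1M_2M_3/X)^{1/2}$. Then
\[
\tau\ll T,\qquad e\ll T^3,\qquad y_i\ll T\sqrt{M_i},\qquad T^2\ll M_4\ll\sqrt X.
\]
Fix $\tau$ and $e$, and one of the $O(X^\e)$ possibilities for $(a_1,a_2,a_3)$.

Each line through the origin contains the vectors $y=(y_1,y_2,y_3)$ of only $O(1)$ triples. Indeed, (\ref{key}) determines the $m_i$ from $y$. For an index with $y_i\ne0$, equation (\ref{my}) and the identity $a_i^2x_0^2-\tau^2x_i^2=4a_i^2m_1m_2m_3-4\tau^2m_i^3$ determine $x_0$. This determines $d$, and then the $\alpha_i$. Scaling $y$ by $c$ scales $d$ by $c^6$, and $-d$ is fundamental.

Let ${\rm rad}(e)$ be the product of the primes dividing $e$, and $e^\flat$ the product of those that do not divide $\tau$. Let $\tau_e$ be the largest divisor of $\tau$ composed of primes dividing $e$.

\begin{lemma}\label{classes}
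The vectors $y$ fall into $O(X^\e)$ classes, each contained in a lattice of index $\gg|e|\,{\rm rad}(e)/\tau_e$. If $y,y'$ are in the same class, then $y'$ is a multiple of $y$ modulo $e^\flat$.
\end{lemma}

\begin{proof}
Let $p^\nu\,\|\,e$ with $\nu\geq1$, and $p^\mu\,\|\,\tau$. We seek local lattices of index at least $p^{\nu-\mu+1}$. Fix the numbers $w_i=\min(v_p(y_i),\nu)$, say with $w_1\le w_2\le w_3$. Put $r=\nu-\mu-2w_2$.

Suppose that $r>0$. Then $a_iy_jy_k/\tau y_i^2\equiv1\pmod{p^r}$ for $i=1,2$. This determines $y_2/y_1$ and $y_3/y_1$ modulo $1+p^r\Z_p$, up to three choices. Each choice confines $y$ to a lattice of index at least $p^{2w_2+2r}\ge p^{\nu-\mu+1}$.

Suppose that $r\le0$. Then the lattice $\prod p^{w_i}\Z_p$ will do, unless $w_1=0$ and $w_2=w_3=(\nu-\mu)/2$. For $p=2$ this exception costs a factor of 2. We show that it cannot occur for odd $p$.

If $\nu=\mu$, then $p$ divides $\tau$ and some $a_i$. So $p\mid y_i$ by (\ref{yz}), which is a contradiction. If $\nu>\mu$, then (\ref{key}) with $i=1$ gives $\mu=v_p(a_1)+\nu-\mu\ge2$, and (\ref{yz}) gives $p\nmid a_1$. So $\nu=2\mu=v_p(a_2a_3)$, and we may assume that $p^\mu\mid a_3$. Now $p\nmid m_3$, since otherwise $p^2\mid\alpha_3$ and hence $p\mid\a_3$. By (\ref{my}), $p^\mu\mid y_3$, contradicting $w_3=\mu/2$.

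Finally, suppose that $\mu=0$. By (\ref{key}), either all the $y_i$ are divisible by $p$, or none is and $r>0$. This gives the last assertion.
\end{proof}

The same reasoning applies over $\R$. Put $\eta_i=y_i/T\sqrt{M_i}$ and $\theta=|e|/|\tau|T^2$, and say $|\eta_1|\ge|\eta_2|\ge|\eta_3|$. Either $\eta_2^2\ll\theta$, or (\ref{key}) determines $y_2/y_1$ and $y_3/y_1$ with relative error $O(\theta/\eta_2^2)$. In both cases $\eta$ is within $O(\sqrt\theta)$ of one of $O(1)$ lines. So $y$ lies in one of $O(1)$ symmetric convex bodies of volume $O(\theta T^4\sqrt X)$.

Fix a class and a body. If the vectors $y$ belonging to both span $\R^3$, then their number is bounded by a constant times the volume divided by the index, and so is
\begin{equation}\label{spanning}
\ll T^2\sqrt X\,\frac{\tau_e}{|\tau|\,{\rm rad}(e)}.
\end{equation}

Suppose instead that they lie in a plane, and let $y,y'$ be two of them that are not proportional. For the triple giving $y$, put
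\[
(\gamma_1,\gamma_2,\gamma_3)=(\beta_2\bar\beta_3,\ \beta_3\bar\beta_1,\ \beta_1\bar\beta_2).
\]
These numbers lie in $\mathcal L=\gamma_1(\a_2\bar\a_3)^{-1}$, which is the set of algebraic integers in $\gamma_1\Q(\sqrt{-d})$. Every nonzero element of $\mathcal L$ has absolute value at least $\sqrt{m_4}$.

We have $y_3=[\gamma_2\bar\gamma_1]$, and cyclically. Hence $\sum y_i\gamma_i=0$, and up to scaling this is the only real linear relation among the $\gamma_i$. By Lemma~\ref{classes}, $\sum y_i'\gamma_i$ is a nonzero element of $e^\flat\mathcal L$. On the other hand, its absolute value is $O(T^2\sqrt X)$ times the angle between the lines through $\eta$ and $\eta'$. This angle is therefore $\gg e^\flat/T\sqrt X$, and the number of triples is
\begin{equation}\label{planar}
\ll1+T\sqrt X/e^\flat.
\end{equation}

We now sum (\ref{spanning}) and (\ref{planar}) over $\tau$ and $e$. By Rankin's trick, $\sum_{e\le X}1/{\rm rad}(e)\ll X^\e$, and only $O(X^\e)$ integers up to $X$ are composed of primes dividing a given integer up to $X$. The total is $O(X^\e(T^4+T^2\sqrt X))=O(X^{1+\e})$. This proves Proposition~\ref{square}.

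\section{Counting pairs of binary cubic forms with proportional discriminants}

\subsection{Weighted counts of forms}

Fix the sign of the discriminant. Put $Y=X^{1/4}$ and $R=X^{\delta_0}$, where $\delta_0>0$ is a small absolute constant. Exponents written $O(1)$ do not depend on $\delta_0$. Let $\phi:\R\to[0,1]$ have Lipschitz constant $R$, be supported on $\pm[\frac12,1]$, and equal 1 there except within $1/R$ of the endpoints.

Let $\Omega\ge0$ be a fixed smooth function supported on $[1,2]\times[3,4]$. With $D=(U^2-4P^3)/a^2$, define
\begin{align*}
W(a,P,U)&=\phi(D/X)\,R^{-2}\,\Omega\Bigl(\frac{a}{R^3|D|^{1/4}},\frac{U}{R^3|D|^{3/4}}\Bigr),\\
w(f)&=W(a,P_f,U_f)\max(0,1-|b/a|).
\end{align*}
The sum of $w$ over the shifts of $f$ is $W$. The forms in the support of $w$ have coefficients $O(R^3Y)$ and $a\asymp R^3Y$.

For a nonzero $v\in\R^2$, let $W_f(v)$ be the value of $W$ on $f$ written in a basis of determinant 1 with first vector $v$. The real forms of discriminant $D$ make up a single $\SL_2(\R)$-orbit. So there is $\gamma_f\in\SL_2(\R)$ such that $W_f(v)=\phi(D/X)R^{-2}\Omega_1(\gamma_fv/R)$, where $\Omega_1$ is a fixed smooth function of compact support. We normalize $\Omega$ so that $\int\Omega_1=\zeta(2)$.

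The map $v\mapsto(a,U)$ has Jacobian $18P^2$ and degree $3u$. Hence $\disc$ carries $w(f)\,df$ to $\bar h_\infty(D)\,dD$, where
\[
\bar h_\infty(D)=\int W\,\frac{da\,dU}{12P^2}=\frac{\zeta(2)}{2u}\,\phi(D/X).
\]
Let $\bar h=\bar h_\infty\prod_p\bar h_p$, a function on the adeles. On integers $D\equiv0,1\pmod4$ it equals $\phi(D/X)/u$.

Call $f$ {\it good} if the powerful part of $a$ and $\gcd(a,b)$ are both at most $R$. Let $h_1(D)$ be the sum of $w(f)$ over the projective $f\in V_\Z$ of discriminant $D$. Let $h_2(D)$ be the same sum restricted to good forms. For $n,n'\le R$, put
\[
\cM=\int_{\R\times\hat\Z}\bar h(nm)\,\bar h(n'm)\,dm.
\]

\begin{lemma}\label{first}
We have $h_2(D)\le h_1(D)\ll h^*(D)$, and
\[
\sum_D|\phi(D/X)h(D)-h_2(D)|\ll X^{1+\e}R^{-1/2}.
\]
Each of the sums $\sum_m\bar h(nm)h_2(n'm)$ and $\sum_m\bar h(nm)\bar h(n'm)$ equals $\cM+O(X^{1+\e}R^{-1/2})$.
\end{lemma}

\begin{proof}
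A projective class contributes to $h_1$ the sum of $W_f(v)$ over primitive $v\in\Z^2$. A symmetric convex planar region contains $O(1+{\rm area})$ primitive points, so this sum is $O(1)$. Let $\lambda$ be the length of a shortest vector of $\gamma_f\Z^2$. If $\lambda\ge R^{-1/2}$, then M\"obius inversion shows that the sum is $\phi(D/X)+O(R^{-1/2}\log R)$.

Every class has $\gg\lambda^{-2}$ representatives with $a\ll Y\lambda^3$, $b\ll Y\lambda$, $c\ll Y/\lambda$ and $d\ll Y/\lambda^3$. This box has $O(X)$ integer points with $a\neq0$. Summing dyadically, we see that $O(X/R)$ irreducible classes have $\lambda<R^{-1/2}$. By the rational root theorem, the support of $w$ contains $O((R^3Y)^{3+\e})$ reducible forms.

In the support of $w$, each $(a,b)$ allows $O(Y/R)$ values of $c$ and then $O(Y/R^3)$ values of $d$. A proportion $O(R^{-1/2})$ of the pairs $(a,b)$ is not good. So $\sum(h_1-h_2)\ll XR^{-1/2}$, and the displayed estimate follows.

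For the last assertion we may thus replace $h_2$ by $h_1$. Detect projectivity by summing $\mu(q)$ over the divisors $q$ of the Hessian. For $q\le X^{1/20}$, count forms in residue classes modulo $4n'q$. The main terms, completed to all $q$, add up to $\cM$.

For larger $q$, fix $(a,b,c)$ with $P_f\neq0$. There are $O(X^\e)$ choices of $q\mid P_f$, and each determines $d$ modulo $q/\gcd(q,a,b,c)$. There are $O(R^{O(1)}Y^{2+\e})$ forms with $P_f=0$. The total error is therefore $O(R^{O(1)}X^{19/20+\e})$. The sum of $\bar h(nm)\bar h(n'm)$ is evaluated by splitting into classes modulo~4.
\end{proof}

The rest of this section proves the following bound.

\begin{proposition}\label{pairs}
If $n,n'\le R$ and $nn'$ is not a square, then
\[
\sum_mh_2(nm)\,h_2(n'm)\le\cM+O(X^{1+\e}/R).
\]
\end{proposition}

The sum counts pairs of good projective forms $f,g$ with $n'\mid\disc(g)$ and $\disc(f)=\kappa\,\disc(g)$. We take $g$ up to shifts, write $a=f(1,0)$ and $t=g(1,0)$, and give the pair the weight $w(f)W(t,P_g,U_g)$. As $g$ is good, the part of $t$ composed of bad primes is $R^{O(1)}$.

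Since $\kappa>0$ and $\h$ is isotropic, $\cA\otimes\R$ is $M_3(\C)$ with the adjoint involution of an indefinite Hermitian form. Fix a standard such form, and a Euclidean norm on the resulting space $\h_\R$, which has signature $(4,4)$.

Remark~\ref{bounded} applies with $M=R^{O(1)}$. Because $\sigma$ reverses words, in that model $\sigma$ is given by a Hermitian matrix which, like its inverse, has size $R^{O(1)}$. So for a suitable constant $c_1$ there is an identification with the standard model in which $|A|,|B|\le R^{c_1}/4$. Call an identification {\it bounded} if $|A|,|B|\le R^{c_1}$. By Remark~\ref{bounded}, any two bounded identifications differ by an element of $H(\R)$ of size $R^{O(1)}$.

Let $Z$ be a large fixed power of $R$. Call the pair {\it cuspidal} if, in some bounded identification, $\Lambda$ has a nonzero vector shorter than $1/Z$.

\subsection{Counting pairs in the cusp}

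\begin{lemma}\label{cusp}
The cuspidal pairs have total weight $O(X^{1+\e}(R^{-1}+R^{O(1)}Z^{-1/3}))$.
\end{lemma}

\begin{proof}
First discard the pairs for which $a$ and $t$ have a squarefree common divisor $q>R$ prime to 6. Fix $g$, $q$ and the class of $f$. The primitive $v$ with $q\mid f(v)$ lie in at most $3^{\omega(q)}$ lattices of index $q$, so their total weight is $O(X^\e/R)$. By Proposition~\ref{square}, the discarded pairs have weight $O(X^{1+\e}/R)$.

For a remaining pair, consider the bad primes and the primes whose square divides $at$. Multiply the part of $at$ composed of these primes by $c_0nn'$, and let $\rho$ be a high fixed power of the product. Then $\rho=R^{O(1)}$. Given $(a,t)$, there are $O(X^\e)$ possibilities for $\rho$ and the set of bad primes. By Lemma~\ref{lattice}, the bilinear form takes values in $\rho^{-1}\Z$ on $\Lambda$.

\smallskip\noindent{\it Step 1: the space $A^\perp/A$.}
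Let $E=\Q(\alpha,\omega)$, where $\alpha^3=\det A$. Its only quadratic subfield is $\Q(\sqrt{-3})$. As $\kappa$ is not a square, $K\not\subset E$. Over $E$, the idempotents of $A$ are fixed by $\sigma$, and $A^\perp/A$ is the off-diagonal part of $\h$. The involution interchanges the entries $b_i$ and $b_i'$ in (\ref{normal}). So $A^\perp/A$ is an orthogonal sum of three multiples of the norm form of $KE/E$.

This has two consequences. The signed discriminant of $A^\perp/A$ is not a square, so it has no isotropic subspace of dimension 3. Also, every nonzero isotropic $C\in A^\perp/A$ has some $\xi_i\neq0$, so Lemma~\ref{param} applies to $(A,C)$.

\smallskip\noindent{\it Step 2: short vectors.}
Let $\Lambda_A$ be the image of $\Lambda\cap A^\perp$ in $A^\perp/A$, with the quotient norm. A vector of $\Lambda$ shorter than $1/Z$ is orthogonal to $A$, by integrality. It is not of the form $cA$ with $c\ne0$, since that would make $\rho c^3a$ integral and force $|c|\ge R^{-O(1)}$. So the first minimum $\lambda_1$ of $\Lambda_A$ is at most $1/Z$. Let $\lambda_2$ be the second minimum, or 1 if that is smaller.

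Vectors of $\Lambda_A$ shorter than a suitable $R^{-O(1)}$ are isotropic, orthogonal to one another, and orthogonal to $B$. By Step 1, the third minimum is at least $R^{-O(1)}$. Hence $\Lambda_A$ has at most $R^{O(1)}/\lambda_1\lambda_2$ vectors of length $R^{O(1)}$.

There is an isotropic vector $C\in\Lambda_A$ of length $\lambda_1$. There is also one of length at most $R^{O(1)}\lambda_2$ for which $\det(xA+yC)$ has nonzero discriminant. If $\lambda_2\ge R^{-O(1)}$, take $C=B$. Otherwise the first two minima span an isotropic plane, which contains $B$ by Step~1. The discriminant is a nonzero sextic form on this plane, so a bounded combination of the two minimal vectors will do.

\smallskip\noindent{\it Step 3: the invariants of a short vector.}
Let $C\in\Lambda_A$ be nonzero and isotropic, of length at most $R^{O(1)}\lambda$ with $\lambda\le1$. Let $(f_1,P_1,U_1)$ be the invariants of $(A,\rho C)$. By Lemma~\ref{lattice}, $f_1$ is integral, and $(t,P_1,U_1)$ comes from an integral form $g_1$. For some $T=R^{O(1)}Y\lambda$, we have
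\[
P_{f_1},P_1\ll T^2,\qquad U_{f_1},U_1\ll T^3,\qquad \disc(f_1)\ll R^{O(1)}X\lambda^6.
\]
By Step 1, $(P_{f_1},P_1)\neq(0,0)$, so $T\gg1$. We count the tuples $(a,P_{f_1},U_{f_1},t,P_1,U_1)$.

For a form of discriminant $D\neq0$, the functions $(U\pm a\sqrt D)/2$ of the first basis vector are cubes of linear forms, whose determinant has absolute value $\sqrt{|D|}$. So each class supplies $O(1+T^2/\sqrt{|D|})$ triples $(a,P,U)$ in our range. By Cauchy--Schwarz and Proposition~\ref{square}, there are $O(R^{O(1)}X^{1+\e}\lambda^4)$ tuples with nonzero discriminant.

If the discriminant vanishes, then $U^2=4P^3$ for both forms. There are $O(R^{O(1)}Y^2T^2)=O(R^{O(1)}X\lambda^2)$ such tuples.

\smallskip\noindent{\it Step 4: recovering the pair.}
A tuple determines $\cA$, $\sigma$, $A$ and $C$. We claim that it leaves $O(R^{O(1)}X^\e)$ possibilities for $\Lambda$ and for the norm, the latter up to a factor $R^{O(1)}$. Lemma~\ref{lattice}(d) deals with the primes that divide $at$ but not $\rho$.

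At any other place, we may take $A$ to be diagonal in the model of Lemma~\ref{lattice}(a), or in the real model. This costs a further power of $\rho$ or $R$, since the idempotents are explicit polynomials in $A/\alpha$. As $\sum\xi_i=0$, the two largest of the $\xi_i$ for $C$ are comparable; say they are $\xi_1,\xi_2$. Up to diagonal units, the model is determined by the absolute values of the entries $b_1,b_2$ of $C$. All entries are bounded above, so $b_1b_1'=\xi_1$ and $b_2b_2'=\xi_2$ also bound $b_1,b_2$ below.

At infinity this leaves $O(\log^2X)$ dyadic possibilities. At $p$, the two valuations lie in intervals of length $O(v_p(\rho\gcd(P_{f_1},P_1)))$. If $p\nmid\rho$, they are integers, since the model is unramified, and they determine $\Lambda_p$. If $p\mid\rho$, their integer parts leave $|\rho|_p^{-O(1)}$ choices for $\Lambda_p$. The claim follows.

By Step 2, there are then at most $R^{O(1)}/\lambda_1\lambda_2$ choices for $B\in\Lambda_A$. Each determines $P_f,U_f,P_g,U_g$, and by \S\ref{recall} these leave $R^{O(1)}$ pairs $(f,g)$. Using either choice of $C$ from Step~2, we find that the pairs with $\lambda_1,\lambda_2$ in given dyadic ranges number
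\[
\ll R^{O(1)}X^{1+\e}\,\frac{\min(\lambda_1^2,\lambda_2^4)}{\lambda_1\lambda_2}\le R^{O(1)}X^{1+\e}(\lambda_1\lambda_2)^{1/3}.
\]
As $\lambda_1\lambda_2\le1/Z$, and there are $O(\log^2X)$ ranges, the lemma follows.
\end{proof}

\subsection{Equidistribution of the lattices}

We use the following theorem. Integrals over closed orbits are taken with respect to the invariant probability measure.

\begin{theorem}[{\cite[Thm.~1.3]{EMV}}]\label{emv}
Let ${\bf G}$ be a semisimple $\Q$-group and $\Gamma$ a congruence subgroup. Let $H_0\subset{\bf G}(\R)$ be connected and semisimple, without compact factors, and suppose that its Lie algebra has trivial centralizer. There are $c,V_0>0$ and a Sobolev norm $\mathcal S$ with the following property. For every closed orbit $H_0z$ in ${\bf G}(\R)/\Gamma$ and every $V\ge V_0$, there is a subgroup $S\supset H_0$ such that $Sz$ is closed of volume at most $V$, and
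\[
\Bigl|\int_{H_0z}\Psi-\int_{Sz}\Psi\Bigr|\le V^{-c}\mathcal S(\Psi)\qquad\mbox{for all }\Psi\in C_c^\infty.
\]
\end{theorem}

It is also shown in \cite[\S3]{EMV} that there are only finitely many intermediate groups $S$, and that a fixed compact set carries half the mass of every closed $H_0$-orbit.

We take $H_0={\rm PU}(2,1)$ and $G_0={\rm SO}(4,4)^\circ$, acting diagonally on pairs of lattices in $\h_\R$. Rescaling the lattices gives a point of $(\SL_8(\R)/\SL_8(\Z))^2$. The theorem applies because $H_0$ is absolutely irreducible on $\h_\R$. We work in this fixed space to obtain uniformity in $\kappa$.

\begin{lemma}\label{equi}
Let $T\ge2$, and let $z=(L,L')$ be a pair of lattices with $L'\subset L$ and covolumes in $[1/T,T]$. Suppose that the form takes values in $q^{-1}\Z$ on $L$ for an integer $q\le T$, and that $H_0z$ is closed of volume at least $V$. Let $\Psi$ have supremum and Lipschitz constant at most $T$, and be supported on pairs with no nonzero vector shorter than $1/T$. Then, for an absolute $c>0$,
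\[
\int_{H_0z}\Psi=\int_{G_0z}\Psi+O(T^{O(1)}V^{-c}).
\]
\end{lemma}

\begin{proof}
We may assume that $V\ge2V_0$, and apply Theorem~\ref{emv} with $V/2$. After smoothing $\Psi$ and decreasing $c$, we obtain the assertion with $Sz$ in place of $G_0z$. The volume bound shows that $S^\circ\neq H_0$. The complexification of ${\rm Lie}(G_0)/{\rm Lie}(H_0)$ is ${\rm Sym}^3\C^3$ plus its dual, and complex conjugation interchanges the summands. So either $S^\circ=G_0$ or $S^\circ\not\subset G_0$.

Let $\mathcal Z$ be the set of nested pairs with the same covolumes as $z$ and the same integrality property. Suppose that a point of $\mathcal Z$ in a fixed compact set is carried into $\mathcal Z$ by an element $(\gamma,\gamma')$ within $T^{-O(1)}$ of the identity. Integrality of the Gram matrix gives $\gamma\in G_0$, and the inclusion of lattices then gives $\gamma'=\gamma$.

Suppose that $Sz\neq G_0z$. Then some bounded $s\in S$ moves every point of $H_0z$ in the compact set to a distance at least $T^{-O(1)}$ from $G_0z$. If $S^\circ\not\subset G_0$, take a small step in a fixed direction transverse to $G_0$. If $S^\circ=G_0$, take $s$ in a suitable other component. Such an $s$ normalizes $G_0$, and so preserves $\mathcal Z$.

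Let $\Psi_0$ be the distance to $G_0z$, multiplied by a fixed cutoff. The functions $\Psi_0$ and $\Psi_0\circ s$ have the same integral over $Sz$. Their integrals over $H_0z$ are 0 and at least $T^{-O(1)}$, respectively. Hence $V\ll T^{O(1)}$, and then the lemma is trivial.
\end{proof}

\subsection{Counting pairs outside the cusp}

Fix $t$. On $\cX(\R)$, put $\Phi_\infty(f,P,U)=w(f)W(t,P,U)$. On $\cX(\Q_p)$, let $\Phi_p(f,P,U)$ be 0 unless $f$ is integral and projective. In that case let it be the number of projective $g\in V_{\Z_p}$, up to shifts, with invariants $(t,P,U)$ and $n'\mid\disc(g)$. By the Chinese remainder theorem, the product $\Phi$ of these functions counts our pairs, apart from the goodness conditions.

Give $\cX'$ the Leray form
\[
\omega_\cX=\frac{df\,dP\,dU}{t^2\,d\bigl(\disc(f)-\kappa(U^2-4P^3)/t^2\bigr)}.
\]
For $g=(t,b,c,d)$ we have $db\,dc\,dd=t^{-3}db\,dP\,dU$. Integrating first over $f$ therefore gives
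\begin{align*}
\mathfrak J(t):=\int\Phi_\infty\,|\omega_\cX|&=\int_{\R^3}w(g)\,\bar h_\infty(\kappa\,\disc(g))\,db\,dc\,dd,\\
\mathfrak S(t):=\prod_p\int\Phi_p\,|\omega_\cX|_p&=\prod_p\int_{\substack{g\ {\rm projective}\\ n'\mid\disc(g)}}\bar h_p(\kappa\,\disc(g))\,db\,dc\,dd.
\end{align*}
For $p\nmid2nn'$ the local factor is $(1-p^{-2})^2$, whatever $t$ may be. So $\mathfrak S$ is bounded and has period $4nn'$. Comparing a sum with an integral, we obtain
\begin{equation}\label{sumt}
\sum_t\mathfrak S(t)\mathfrak J(t)=\cM+O(R^{O(1)}Y^3).
\end{equation}

The {\it type} of a point in the support of $\prod_p\Phi_p$ consists of its set of bad primes and the isomorphism classes of all the $(\cA_p,\sigma,\Lambda_p)$. Let $\nu$ be the integral of $\prod_p\Phi_p$ over the points of a given type. The sum of $\nu$ over distinct types is at most $\mathfrak S(t)$.

\begin{lemma}\label{bulk}
Fix a type arising from a pair with $g$ good. For an absolute $c>0$, the sum of $\Phi$ over the noncuspidal rational points of this type is at most
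\[
\nu\,\Bigl(\mathfrak J(t)\bigl(1+O(X^\e Z^{-1/2})\bigr)+O\bigl(Y^3(RZ)^{O(1)}X^{-c}\bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
{\it Step 1: unfolding.}
By the Hasse principle for adjoint groups \cite[Ch.~6]{PR}, all rational points of the type have the same $(\cA,\sigma)$. Let $\Lambda$ be the lattice of one of them. Galois acts nontrivially on the character group $\Z/3\Z$ of the fundamental group of $H$. Hence the Tamagawa number of $H$ is 1, by Ono's formula~\cite{Ono}.

Let $\omega_\cY$ be the Leray form on $\cY$, normalized by $\Lambda$. Dividing it by an invariant form on $H$ gives a nowhere vanishing top form on $\cX'$. The ratio of this form to $\omega_\cX$ extends to a unit on the normal weighted cone $\cX$, and so is constant. We may therefore choose $\omega_H$ with $\omega_\cY=\omega_H\,\omega_\cX$. By (\ref{inv}), the resulting measure on $H(\R)$ is within a factor $R^{O(1)}$ of $Y^{-3}$ times a fixed Haar measure.

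We lift $\Phi$ to a function $\varphi=\varphi_\infty\varphi_\fin$ on $\cY(\A)$. Let $\psi(A,B)$ be a Lipschitz cutoff that equals 1 when $|A|,|B|\le R^{c_1}/2$ and vanishes unless $|A|,|B|\le R^{c_1}$. Put
\[
\varphi_\infty(\y)=\frac{\psi(\y)\,\Phi_\infty(\pi\y)}{\int_{H(\R)}\psi(\gamma\y)\,d\gamma}.
\]
Where the numerator is nonzero, the integrand is 1 on a translate of a fixed neighborhood of the identity. It vanishes unless $\gamma$ has size $R^{O(1)}$. So $\varphi_\infty$ has supremum and Lipschitz constant at most $R^{O(1)}Y^3$.

Put $\varphi_p(\y)=\Phi_p(\pi\y)/{\rm vol}({\rm Stab}\,\Lambda_p)$ if the lattice of $\y$ is $\Lambda_p$ and $p$ is of the kind prescribed by the type. Put $\varphi_p(\y)=0$ otherwise. The integral of $\varphi$ along an $H(\A)$-orbit is then $\Phi$, restricted to the type. Thus $\int\varphi_\infty=\mathfrak J(t)$ and $\int\varphi_\fin=\nu$.

Let $\chi$ be a Lipschitz function on lattices, with values in $[0,1]$. Take it to be 1 when the shortest vector has length at least $1/Z$, and 0 when that length is at most $1/2Z$. By Lemma~\ref{param}, our sum is at most
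\begin{equation}\label{unfold}
\int_{H(\A)/H(\Q)}\chi(\gamma_\infty\gamma_\fin^{-1}\Lambda)\sum_{\y\in\cY(\Q)}\varphi(\gamma\y)\,d\gamma.
\end{equation}

\noindent{\it Step 2: sieving.}
Suppose that $p$ is not bad. By Lemma~\ref{lattice}(b) and \S\ref{recall}, $\varphi_p$ is a constant times the indicator function of the isotropic pairs in $\Lambda_p^2$ outside a set $\mathcal B_p$ defined modulo $p$. This set consists of the pairs for which $f$ is not projective, or $P\equiv U\equiv0$, or $P\equiv t\equiv0$. Let $\varrho(p)$ be its relative measure.

The isotropic pairs in $\Lambda_p^2$ have measure $1+O(p^{-2})$. Indeed, $\#\cY(\F_p)=p^{13}(1+O(p^{-2}))$, and passing to a sublattice of index $j$ in the plane multiplies the measure by $j^{-5}$.

For ordinary $p$, there are $p^5(1-p^{-2})^2$ allowed points in $\cX(\F_p)$. By Lemma~\ref{param} and Lang's theorem, each has $\#H(\F_p)=p^8(1+O(p^{-2}))$ preimages. So $\varrho(p)\ll p^{-2}$. For special $p$, the set $\mathcal B_p$ is cut out by a proper subvariety of bounded degree in the geometrically irreducible variety $\cY$ over $\F_p$. So $\varrho(p)\ll1/p$. By the choice of $c_0$, we may assume that $\varrho(p)\le\frac12$ in both cases.

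Replace the condition of avoiding every $\mathcal B_p$ by the majorant $(\sum\mu(q))^2$. The sum is over $q\le Z$, free of bad primes, such that $\y\in\mathcal B_p$ for all $p\mid q$. This gives a function $\varphi^+_\fin\ge\varphi_\fin$. We have $\sum_{q>Z}\mu^2(q)3^{\omega(q)}\varrho(q)\ll X^\e Z^{-1/2}$ and $\prod(1-\varrho(p))\gg X^{-\e}$. Hence
\begin{equation}\label{sievemass}
\int\varphi^+_\fin=\nu\,\bigl(1+O(X^\e Z^{-1/2})\bigr).
\end{equation}

At the bad primes, Lemma~\ref{lattice}(a) shows that $\prod\varphi_p$ is defined modulo an integer of size $R^{O(1)}$. By Hensel's lemma, its supremum is therefore at most $R^{O(1)}$ times its integral.

All our local conditions are invariant under the action of $\GL_2(\Z_p)$ on $(A,B)$. Two pairs that generate the same subgroup of $\Lambda/q\Lambda$ are equivalent under $\GL_2(\Z/q\Z)$. So we may expand the square and apply M\"obius inversion on subgroups. This writes $\varphi^+_\fin$ as a linear combination of the indicator functions of the sets $(\Lambda'\otimes\hat\Z)^2$, where $\Lambda'\subset\Lambda$ has index at most $(RZ)^{O(1)}$. The absolute values of the coefficients sum to $O(\nu(RZ)^{O(1)}X^\e)$.

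\smallskip\noindent{\it Step 3: the orbits are large.}
Let $\Lambda^0$ be obtained from $\Lambda$ by substituting $\Lambda_p^0$ at the special primes. The stabilizer of $\Lambda$ in $H_0$ is contained in that of $\Lambda^0$. The $\Q_p$-points of the simply connected cover of $H$ have image of index at most 9 in $H(\Q_p)$ at these primes. So strong approximation and Lemma~\ref{lattice}(c) show that the index of the one stabilizer in the other is $\gg\prod_{p\ {\rm special}}p^{1/2}$.

By the Kazhdan--Margulis theorem, the covolumes of lattices in $H_0$ are bounded below. Hence the closed orbit $H_0\Lambda$ has volume $\gg Y^{1/2}R^{-O(1)}$. The same holds for each $\gamma_\fin^{-1}\Lambda$, and so for each pair $\gamma_\fin^{-1}(\Lambda,\Lambda')$.

\smallskip\noindent{\it Step 4: passing to the orthogonal group.}
Extend $\varphi_\infty$ to a Lipschitz function on $\h_\R^2$, supported so close to the isotropic locus that, by integrality, it vanishes on all other pairs of vectors in our lattices. Apply Lemma~\ref{equi}, with $T=(RZ)^{O(1)}$, to
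\[
\Psi(L,L')=Y^{-3}\chi(L)\sum_{\y\in L'^2}\varphi_\infty(\y),
\]
for each $\Lambda'$ and each $\gamma_\fin$. Within the stated error, we may thus replace every $H_0$-average in (\ref{unfold}), with $\varphi^+_\fin$ in place of $\varphi_\fin$, by a $G_0$-average. After recombining the $\Lambda'$ the integrand is nonnegative, so we may drop $\chi$.

By strong approximation, each resulting average is an integral over $G(\A)/G(\Q)$, where $G={\rm Spin}(\h)$. The stabilizer in $G$ of a point of $\cY$ is an extension of a spin group of signature $(2,2)$ by a unipotent group. Its first Galois cohomology is trivial over $\Q$ and over every completion, so $\cY(\Q)$ and $\cY(\A)$ are single orbits. Both $G$ and the stabilizer have Tamagawa number~1. Unfolding gives the Siegel--Weil mean value formula \cite{We},
\[
\int_{G(\A)/G(\Q)}\sum_{\y\in\cY(\Q)}\varphi'(\gamma\y)\,d\gamma=\int_{\cY(\A)}\varphi'\qquad(\varphi'\ge0).
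\]
Each average therefore equals $\mathfrak J(t)\int\varphi^+_\fin$. Since $H(\A)/H(\Q)$ has volume 1, the lemma follows from (\ref{sievemass}).
\end{proof}

Now sum Lemma~\ref{bulk} over the types and over $t\ll R^3Y$, and use (\ref{sumt}) and Lemma~\ref{cusp}. Choose $Z$ to be a sufficiently large power of $R$, and then $\delta_0$ sufficiently small. This proves Proposition~\ref{pairs}.

\section{Bilinear sums of the number of 3-torsion elements (Proof of Theorem~\ref{bilinear})}

By linearity we may assume that $0\le\beta_n\le1$. The terms with $|mn|\le X/N$ contribute $O(X^{1+\e}/N)$, by Proposition~\ref{square}. Divide the other terms into dyadic ranges. It then suffices to treat $X/2<\pm mn\le X$, and if $\delta$ is small we may assume that $2N\le R^{1/4}$.

By (\ref{hdelta}) and Lemma~\ref{first}, we may replace $\Delta$ on this range by $u(h_2-\bar h)$, at a cost of $O(X^{1+\e}R^{-1/2})$. Here the squares, and the $D$ with $\phi(D/X)\ne1$, are handled by Cauchy--Schwarz and Proposition~\ref{square}. By Cauchy--Schwarz in $m$, the square of the resulting sum is
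\[
\ll\frac XN\sum_{n,n'}\beta_n\beta_{n'}\sum_m(h_2-\bar h)(nm)\,(h_2-\bar h)(n'm).
\]

If $nn'$ is not a square, then Lemma~\ref{first} and Proposition~\ref{pairs} show that the inner sum is at most
\[
\cM-2\cM+\cM+O(X^{1+\e}R^{-1/2}).
\]
An upper bound is all we need, since $\beta_n\ge0$. These pairs therefore contribute at most $O(X^{1+\e})$ to the triple sum.

For each $n$, there are $O(\sqrt N)$ values of $n'$ with $nn'$ a square. These pairs contribute
\[
\ll\sqrt N\sum_n\sum_m(h_2-\bar h)(nm)^2\ll\sqrt N\,X^{1+\e},
\]
by the divisor bound and Proposition~\ref{square}. Theorem~\ref{bilinear} follows.

\section{The mean number of 3-torsion elements in thin families (Proofs of Theorems~\ref{main}, \ref{mass} and~\ref{smooth})}

\subsection{Discriminants with and without a small prime factor}

\begin{lemma}\label{ramare}
Fix $0<\eta<\delta$ and a nonzero integer $s$. Let $\theta$ be multiplicative, with $|\theta|\le1$. The sum of $\theta(m)\Delta(sm)$ over the positive integers $m\le X/|s|$ having a prime factor in $(X^\eta,X^\delta]$ is $O(X^{1-\eta/5})$, uniformly in $\theta$.
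\end{lemma}

\begin{proof}
The $m$ divisible by the square of a prime in the interval contribute $O(X^{1-\eta/2+\e})$, by Cauchy--Schwarz and Proposition~\ref{square}. Let $\omega^*(m)$ be the number of prime factors of $m$ in the interval. By Ramar\'e's identity, our sum equals
\[
\sum_{m}\frac{\theta(m)}{1+\omega^*(m)}\sum_{\substack{X^\eta<p\le X^\delta\\ |s|mp\le X}}\theta(p)\,\Delta(smp),
\]
up to the same error. Apply Theorem~\ref{bilinear} to each dyadic range of $p$.
\end{proof}

For the other discriminants we use a sieve bound, as in \cite{CKPS}. By \cite[Thm.~1.3]{BTT}, for squarefree $q$ the sum of $|\Cl_3(d)|$ over fundamental $d$ with $|d|\le x$ and $q\mid d$ is
\[
Cx\prod_{p\mid q}(p+1)^{-1}+O(qx^{5/6}),
\]
where $C$ is a constant. Selberg's sieve then gives, uniformly for every set $\mathcal Q$ of primes,
\begin{equation}\label{selberg}
\sum_{\substack{|d|\le x\\ p\mid d\,\Rightarrow\,p\notin\mathcal Q}}|\Cl_3(d)|\ll x\prod_{p\in\mathcal Q,\ p\le x}\Bigl(1-\frac1p\Bigr).
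\end{equation}

\subsection{Families with restricted ramification (Proofs of Theorems~\ref{main} and~\ref{mass})}

Fix the sign, and let the conditions defining $\cP$-acceptability hold for $p>p_0$. By a {\it $\cP$-number} we mean a squarefree product of primes in $\cP$. Put
\[
L(X)=X\prod_{p\le X,\ p\notin\cP}\Bigl(1-\frac1p\Bigr)\asymp\frac X{\log X}\prod_{p\le X,\ p\in\cP}\Bigl(1+\frac1p\Bigr).
\]

We first show that the family has $\gg L(X)$ members up to $X$. Let $D_0$ be the discriminant of one of them, and put $q_0=8|D_0|\prod_{p\le p_0}p$. Then $D_0m$ belongs to the family for every $\cP$-number $m\equiv1\pmod{q_0}$.

There are $\gg L(x)$ $\cP$-numbers up to $x$ that avoid any given finite set of primes. To see this, count the products $m'p$ with $m'\le x^{1/3}$ and $\sqrt x<p\le x/m'$, using the positive lower density of $\cP$. We may thus use only primes whose class modulo $q_0$ contains infinitely many elements of $\cP$. Any such number can be moved into the class of 1 by multiplying it by one of finitely many fixed $\cP$-numbers. This proves the lower bound.

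Next, write the discriminants in the family as $D=dk^2$ with $d$ fundamental. A prime $p>p_0$ outside $\cP$ can divide $d$ only if it divides $k$. By (\ref{cond}) and (\ref{selberg}), the orders of conductor $k>k_0$ contribute
\begin{equation}\label{tail}
\ll L(X)\sum_{k>k_0}k^{-2+\e}+X^{3/4+\e}
\end{equation}
to the sum of $1+|\Delta|+|\I_3|$. The last term accounts for $k>X^{1/4}$.

The orders of conductor at most $k_0$ have $D=sm$. Here $s$ runs over a finite set, and $m$ runs over the $\cP$-numbers in certain invertible residue classes to a fixed modulus. We detect these classes by Dirichlet characters. By Lemma~\ref{ramare}, the sum of $\Delta(D)$ over those $D$ with a prime factor in $(X^\eta,X^\delta]$ is $o(L(X))$. By (\ref{cond}) and (\ref{selberg}), the other $D$ contribute
\[
\ll_{k_0}L(X)\prod_{p\in\cP,\ X^\eta<p\le X^\delta}\Bigl(1-\frac1p\Bigr)\ll L(X)\,(\eta/\delta)^{c},
\]
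for large $X$, where $c>0$ depends only on $\cP$. Letting $X\to\infty$, then $\eta\to0$, and then $k_0\to\infty$, we see that $\Delta$ has mean 0. This proves Theorem~\ref{main}, and with it Corollary~\ref{fields}.

\medskip
For Theorem~\ref{mass}, it remains to find the mean of $|\I_3(\O)|=\prod_p|\I_3(\O\otimes\Z_p)|$. Restrict to conductors dividing $k_0!$, where $k_0>p_0$. Let $S(x)$ count the $\cP$-numbers $m\le x$ with no prime factor up to $k_0$. Since $\cP$ has a positive density, Wirsing's theorems \cite{Wi} show that $S(x/s)\sim S(x)/s$ for fixed $s$. They also show that a real character $\chi$ has mean zero over these $m$ when $\sum_{p\in\cP}(1-\chi(p))/p$ diverges. By hypothesis this holds for every nontrivial $\chi$.

Prescribing the completions $\fo_p$ for $p\le k_0$ amounts to prescribing $|s|=\prod\Disc_p(\fo_p)$, together with the class of $m$ modulo squares in $\prod_{p\le k_0}\Z_p^\times$. So each choice occurs with frequency proportional to $1/\prod\Disc_p(\fo_p)$. Letting $k_0\to\infty$ and using (\ref{tail}), we find that the mean of $|\I_3(\O)|$ is $M_\Sigma$. Theorem~\ref{mass} now follows from Theorem~\ref{main}.

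\subsection{Discriminants without large prime factors (Proof of Theorem~\ref{smooth})}

For either family, the sum of $\Delta$ is a fixed linear combination of sums $\sum_{m\le X/|s|}\theta(m)\Delta(sm)$. Here $s\mid8$, and $\theta$ is multiplicative, bounded by 1, and supported on integers with no prime factor above $y$.

If $y\ge X^{\delta/2}$, the family has $\gg X$ members. Lemma~\ref{ramare}, (\ref{cond}) and (\ref{selberg}) then show, as above, that the sums are $o(X)$ uniformly in $y$.

Suppose that $y<X^{\delta/2}$. By Cauchy--Schwarz and Proposition~\ref{square}, we may discard the $m\le X^\delta$, and the $m$ divisible by a prime power exceeding $X^{\delta/2}$, at a cost of $O(X^{1-\delta/8+\e})$.

For each remaining $m$, multiply its prime power factors together, in increasing order of the primes, until the product $n$ first exceeds $X^{\delta/2}$. Then $m=nm'$ with $n\le X^\delta$. Apart from $nm'\le X/|s|$, the only condition linking $n$ and $m'$ is that the largest prime factor of $n$ is less than the smallest prime factor of $m'$. A Fourier expansion separates this inequality at the cost of a factor $O(\log X)$. By Theorem~\ref{bilinear}, each sum is $O(X^{1-\delta/8+\e})$.

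On the other hand, counting products of distinct odd primes up to $(\log X)^A$ shows that the family has at least $X^{1-1/A-o(1)}$ members. Theorem~\ref{smooth} therefore holds with $A=9/\delta$.

\end{document}
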